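\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\g}{\mathfrak g}
\newcommand{\w}{\mathfrak w}
\newcommand{\F}{\mathscr F}
\newcommand{\Pol}{\mathscr P}
\newcommand{\B}{\mathcal B}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\gr}{\nabla_{H}}
\newcommand{\lap}{\Delta_{H}}

\title{The two-phase Bernoulli problem in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
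In 1984 Alt, Caffarelli and Friedman proved that minimizers of the two-phase Bernoulli functional in $\R^n$ are Lipschitz continuous. Their proof, and Caffarelli's subsequent theory of the free boundary, rest on a monotonicity formula which is known to fail in the Heisenberg group, and the sub-Riemannian two-phase problem has remained open. We prove that in every Carnot group minimizers are locally Lipschitz continuous, that flat two-phase free boundaries are $C^\infty$, and that the free boundary of a minimizer is a smooth non-characteristic hypersurface outside a closed set of zero surface measure. We also show that in every non-Abelian Carnot group the Alt-Caffarelli-Friedman functional can be unbounded, which answers a question of Garofalo.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

The two-phase Bernoulli problem is the basic model of an interface across which a harmonic function changes sign, with a prescribed jump in its gradient. We study it in a Carnot group $\G$, where only the horizontal derivatives enter the energy. We are thus concerned with the local minimizers, in an open set $\Om\subset\G$, of
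\begin{equation}\label{J}
J(u,O)=\int_O\big(|\gr u|^2+\chi_{\{u>0\}}\big)\,dp,
\end{equation}
and with the associated free boundary problem
\begin{equation}\label{fbp}
\lap u=0\ \text{ in }\Om\setminus\F(u),\qquad |\gr u^+|^2-|\gr u^-|^2=1\ \text{ on }\F(u)=\Om\cap\pa\{u>0\}.
\end{equation}
Here $u^\pm=\max(\pm u,0)$, and no sign condition is imposed on $u$.

In $\R^n$ the theory began with the works of Alt and Caffarelli \cite{AC} on nonnegative minimizers, and of Alt, Caffarelli and Friedman \cite{ACF} on those which change sign. In the latter case the free boundary condition does not bound either gradient. The Lipschitz estimate was obtained in \cite{ACF} from the monotonicity of
\begin{equation}\label{acf}
\Phi(r)=\frac1{r^4}\int_{B_r}|\gr u_1|^2\,\Gamma\,dp\int_{B_r}|\gr u_2|^2\,\Gamma\,dp,
\end{equation}
where $\Gamma$ is the fundamental solution and $u_1,u_2\ge0$ are subharmonic functions, vanishing at the origin, with $u_1u_2=0$. Caffarelli \cite{C1,C2}, also using \eqref{acf}, proved that flat free boundaries are $C^{1,\alpha}$. Higher regularity follows from the hodograph method of \cite{KNS}. Caffarelli, Jerison and Kenig \cite{CJK} later showed that for many purposes a bound on $\Phi$ can replace monotonicity.

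Much less is known in Carnot groups. The free boundary condition in the Heisenberg group was derived by Dzhugan and Ferrari \cite{DF}. Ferrari, Forcillo and Merlino \cite{FFM} proved the Lipschitz continuity of nonnegative almost minimizers in groups of step two. For two phases the effort has gone into \eqref{acf}. Ferrari and Forcillo \cite{FF} found that $\Phi$ need not be monotone in the first Heisenberg group $\mathbb H^1$, and Ferrari and Giovagnoli \cite{FG} gave examples in other groups. In these examples $u_1-u_2$ is a harmonic polynomial, so $\Phi$ stays bounded as $r\to0$. Garofalo \cite{G} proved a monotonicity formula for a single function, involving the right-invariant gradient, and asked whether a corresponding bound in the spirit of \cite{CJK} holds for two functions. To our knowledge, for minimizers which change sign, neither Lipschitz continuity nor regularity of the free boundary was known in any non-Abelian group.

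Our main result establishes both. We denote by $Q$ the homogeneous dimension of $\G$ and assume $Q\ge3$, which excludes only $\R$ and $\R^2$. Balls, Lipschitz functions and Hausdorff measures refer to the Carnot-Carath\'eodory distance; see Section \ref{S:prel} for the notation. We call a point of $\F(u)$ \emph{regular} if, near it, $\F(u)$ is a $C^\infty$ non-characteristic hypersurface having $\{u>0\}$ on exactly one side, $u$ is $C^\infty$ up to $\F(u)$ from each side, and \eqref{fbp} holds classically.

\begin{theorem}\label{main}
Let $u$ be a local minimizer of \eqref{J} in $\Om\subset\G$. Then $u$ is locally Lipschitz continuous, and there is $C=C(\G)$ such that
\begin{equation}\label{lip}
\|\gr u\|^2_{L^\infty(B(p,r))}\le C\Big(1+r^{-Q}\int_{B(p,2r)}|\gr u|^2\Big)\qquad\text{whenever }B(p,2r)\Subset\Om.
\end{equation}
The free boundary $\F(u)$ has locally finite $\mathcal H^{Q-1}$ measure, and its non-regular points form a relatively closed $\mathcal H^{Q-1}$-null set.
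\end{theorem}

The statement on the free boundary rests on the next theorem, which does not require minimality. For a horizontal unit vector $\nu$, let $x_\nu$ be the corresponding horizontal coordinate. The \emph{two-plane solutions} of \eqref{fbp} are the functions $\alpha x_\nu^+-\beta x_\nu^-$ with $\beta\ge0$ and $\alpha=\sqrt{1+\beta^2}$.

\begin{theorem}\label{flat}
For every two-plane solution $U=\alpha x_\nu^+-\beta x_\nu^-$ there is $\ve>0$ with the following property. If $u$ is a viscosity solution of \eqref{fbp} in $B_1$ such that
\[
|u-U|\le\ve\ \text{ in }B_1,\qquad u\le0\ \text{ in }B_1\cap\{x_\nu\le-\ve\},
\]
then every point of $\F(u)\cap B_{1/2}$ is regular.
\end{theorem}

Our last result shows that the Euclidean route to \eqref{lip} is closed in every non-Abelian group.

\begin{theorem}\label{noacf}
If $\G$ is not Abelian, there exist $\lambda\in(0,1)$ and continuous subharmonic functions $u_1,u_2\ge0$ on $\G$, both nonzero and homogeneous of degree $\lambda$, such that $u_1u_2=0$. In particular, $\Phi(r)=\Phi(1)r^{4\lambda-4}\to\infty$ as $r\to0$.
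\end{theorem}

\begin{remark}
By homogeneity, $\Phi$ remains unbounded if one uses gauge balls, the right-invariant gradient, or an additional bounded, a.e.\ positive weight of degree zero. The question in \cite{G} therefore has a negative answer. We also note that \eqref{lip} is proved below for an arbitrary bounded Borel potential in place of $\chi_{\{u>0\}}$. The optimal dimension of the singular set is not addressed here.
\end{remark}

The idea behind Theorem \ref{flat} comes from the work of Banerjee, Garofalo and Munive \cite{BGM} on Schauder estimates for the Dirichlet problem, which builds on \cite{C3} and on De Silva and Savin \cite{DS1}. Without flattening the boundary, they approximate a solution by products $dP$, where $d$ is the distance from the boundary and $P$ is a stratified polynomial. At each scale $P$ is improved by compactness and then corrected by solving a triangular linear system.

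In our problem the boundary is unknown, so we let $d$ be an unknown stratified polynomial as well. We approximate the positive phase by $d$ and the negative phase by $dP$, so that the two approximations vanish on the same hypersurface. The equations \eqref{fbp} become a nonlinear algebraic system for $(d,P)$, and the triangular structure found in \cite{BGM} shows that this system is a submersion. Approximation of high order is essential: in a group of step $\sigma$, an intrinsic expansion of order $k$ gives only about $k/\sigma$ Euclidean derivatives.

Some further ideas should be credited. The linearization to a Neumann or transmission problem follows De Silva \cite{D} and De Silva, Ferrari and Salsa \cite{DFS}. In place of their Harnack inequality we use the half-relaxed limits of \cite{BP}. That a Lipschitz bound can be obtained without \eqref{acf}, by exploiting flatness where the slope is large, is due in $\R^n$ to Dipierro and Karakhanyan \cite{DK} and to De Silva and Savin \cite{DS2}. We implement this by completing a square, in the manner of Modica and Mortola \cite{MM}.

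Sections \ref{S:prel} and \ref{S:back} contain the notation, the known results which we use, and the analysis of the linearized problem. Theorems \ref{flat}, \ref{main} and \ref{noacf} are proved in Sections \ref{S:flat}, \ref{S:main} and \ref{S:acf}, respectively.

\section{Preliminaries on Carnot groups}\label{S:prel}

A general reference for this section is \cite{BLU}. A Carnot group of step $\sigma$ is a connected, simply connected Lie group $\G$ whose Lie algebra splits as $\g=\g_1\oplus\dots\oplus\g_\sigma$, with $[\g_1,\g_j]=\g_{j+1}$ and $\g_{\sigma+1}=\{0\}$. We fix a scalar product for which the layers are orthogonal. For $\eta\in\g_1$, $X_\eta$ is the corresponding left-invariant vector field. An orthonormal basis identifies $\g_1$ with $\R^m$ and gives fields $X_1,\dots,X_m$. We set $\gr=(X_1,\dots,X_m)$ and $\lap=\sum X_i^2$; the latter does not depend on the basis. The words harmonic and subharmonic refer to $\lap$, and $W^{1,2}$ is the horizontal Sobolev space. A hypersurface is non-characteristic if at each of its points some $X_i$ is transversal to it.

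We denote by $e$ the identity, by $\delta_r$ the dilations, and by $d_C$ the Carnot-Carath\'eodory distance, with balls $B(p,r)$. We write $B_r=B(e,r)$ and $|p|=d_C(p,e)$. The Haar measure of $B(p,r)$ is $cr^Q$, where $Q=\sum j\dim\g_j$.

Given a unit vector $\nu\in\g_1$, we take it as the first vector of the basis. Then $\w=\nu^\perp\subset\g$ is an ideal, and $\W=\exp\w$ is a normal subgroup. We use the coordinates
\[
p=\exp(y)\exp(x\nu),\qquad (x,y)\in\R\times\w.
\]
The function $x=x_\nu$ is a $1$-Lipschitz homomorphism with $\gr x=\nu$, and $\W=\{x=0\}$. Haar measure is $dx\,dy$, and left translations by $\W$ act on $y$ alone. Moreover $X_1=\pa_x$, while $X_2,\dots,X_m$ have polynomial coefficients and contain only derivatives in $y$. Thus
\begin{equation}\label{split}
\lap=\pa_x^2+\sum_{i\ge2}X_i^2.
\end{equation}
If $|p-q|_e$ is the Euclidean distance in these coordinates, then on bounded sets \cite{NSW}
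\begin{equation}\label{nsw}
d_C(p,q)\le C|p-q|_e^{1/\sigma}.
\end{equation}

A coordinate belonging to $\g_j$ has weight $j$. We let $\Pol_k$ be the space of polynomials of weighted degree at most $k$, with $\Pol_{-1}=\{0\}$. The norm $\|\cdot\|$ of a polynomial, or of a tuple of polynomials, is the sum of the absolute values of the coefficients. The $k$-th Taylor polynomial at $e$ of a smooth $f$ consists of the terms of weighted degree at most $k$ in its Taylor series. It differs from $f$ by at most $C\|f\|_{C^{k+1}}|p|^{k+1}$ near $e$, and it is harmonic if $f$ is. The same holds for functions which are smooth up to $\W$ from one side.

The next lemma is the algorithm of \cite{BGM} for a flat boundary.

\begin{lemma}\label{alg}
Given $k\ge1$, $f\in\Pol_{k-2}$ and $P_0\in\Pol_{k-1}$, there is $P\in\Pol_{k-1}$ such that $\lap(xP)=f$, and $P=P_0$ on $\W$.
\end{lemma}

\begin{proof}
For a monomial $q(y)$, \eqref{split} gives
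\[
\lap(x^{j+2}q)=(j+2)(j+1)x^jq+x^{j+2}\sum_{i\ge2}X_i^2q.
\]
If monomials are ordered by their power of $x$, the map $S\mapsto\lap(x^2S)$ on $\Pol_{k-2}$ is therefore triangular with nonzero diagonal. Solve $\lap(x^2S)=f-\lap(xP_0)$ and take $P=P_0+xS$.
\end{proof}

A function $u\in W^{1,2}_{loc}(\Om)$ is a \emph{local minimizer} if $J(u,O)\le J(v,O)$ whenever $O\Subset\Om$ is open and $v-u\in W^{1,2}_0(O)$.

\begin{definition}\label{D:visc}
A function $u\in C(\Om)$ is a viscosity solution of \eqref{fbp} if it is harmonic in $\Om\setminus\F(u)$ and the following holds. Let $q\in\F(u)$, let $\theta\ge0$, and let $D$ be smooth near $q$, with $D(q)=0$ and $\gr D(q)\ne0$. If $u\ge D^+-\theta D^-$ near $q$, then $(1-\theta^2)|\gr D(q)|^2\le1$. If $u\le D^+-\theta D^-$ near $q$, then $(1-\theta^2)|\gr D(q)|^2\ge1$.
\end{definition}

Both notions are preserved by the rescalings $u_{q,r}(p)=r^{-1}u(q\,\delta_rp)$.

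\section{Background material and the linearized problem}\label{S:back}

We freely use the interior estimates and the weak and strong maximum principles for $\lap$. We also use that a continuous nonnegative function which is subharmonic where it is positive is subharmonic. The fundamental solution $\Gamma$ of $-\lap$ is smooth and positive in $\G\setminus\{e\}$, is homogeneous of degree $2-Q$, and satisfies $\Gamma(p^{-1})=\Gamma(p)$. For these facts see \cite{F,BLU}.

The Poincar\'e inequality holds on balls \cite{Je}, as does the relative isoperimetric inequality \cite{GN}. By \cite[Section 3]{HK}, there is $\Lambda\ge1$ such that, if $p,q$ are Lebesgue points of $f$, $d_C(p,q)\le s$, and $|\gr f|\le g$ in $B(p,\Lambda s)$, then
\begin{equation}\label{haj}
|f(p)-f(q)|\le Cs\big(\mathcal Mg(p)+\mathcal Mg(q)\big),
\end{equation}
where $\mathcal M$ is the Hardy-Littlewood maximal operator. We need two further known results. The first is due to Kohn and Nirenberg \cite{KN} (see also \cite{De,BGM}), and the second to Ambrosio, Kleiner and Le Donne \cite{AKL}.

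\begin{theorem}\label{KN}
Let $O$ be an open set whose boundary in a ball $B$ is $C^\infty$ and non-characteristic. Let $v\in C(\overline O\cap B)$ be bounded, harmonic in $O\cap B$, and zero on $\pa O\cap B$. Then $v\in C^\infty(\overline O\cap B)$, and on compact subsets of $\overline O\cap B$ each derivative of $v$ is bounded by $C\sup|v|$, with $C$ independent of $v$.
\end{theorem}

\begin{theorem}\label{AKL}
Let $E\subset\G$ have locally finite horizontal perimeter. For almost every $q$ with respect to the perimeter measure, there are $r_j\to0$ and a unit vector $\nu\in\g_1$ such that $\delta_{1/r_j}(q^{-1}E)\to\{x_\nu>0\}$ in $L^1_{loc}$.
\end{theorem}

We also record a standard barrier estimate.

\begin{lemma}\label{barrier}
Let $O'\Subset O$ be bounded open sets, and let $D\in C^2(O)$ satisfy $|D|+|\lap D|\le K$ and $|\gr D|\ge\frac12$. Let $z\le1$ be continuous in $O\cap\{D\le0\}$, with $\lap z\ge-1$ in $\{D<0\}$ and $z\le0$ on $\{D=0\}$. Then $z\le CD^-$ in $O'\cap\{D\le0\}$, where $C=C(\G,K,O,O')$.
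\end{lemma}

\begin{proof}
Let $2s$ be the Euclidean distance from $O'$ to $\pa O$, and let $q\in O'\cap\{D<0\}$. If first $a$ and then $A$ are chosen large, the function $\psi=A(1-e^{aD})+s^{-2}|p-q|_e^2$ satisfies $\lap\psi\le-1$. It lies above $z$ on the boundary of $\{D<0,\ |p-q|_e<s\}$. Hence $z(q)\le\psi(q)\le AaD^-(q)$.
\end{proof}

\subsection{The transmission problem}
Fix $\nu$ and $\theta\in[0,1)$. Let $\gamma=1$ in $\{x>0\}$ and $\gamma=\theta^2$ in $\{x<0\}$. Set $\G_\theta=\G$ if $\theta>0$, and $\G_0=\{x\ge0\}$. In this subsection all functions are restricted to $\G_\theta$. We call $\phi$ \emph{piecewise smooth} if it is continuous, and smooth up to $\W$ from each side contained in $\G_\theta$. Locally we can then write $\phi=\vf+cx^-$ with $\vf$ and $c$ smooth, and we define on $\W$
\[
\B\phi=\pa_x\phi|_{x=0^+}-\theta^2\,\pa_x\phi|_{x=0^-}=(1-\theta^2)\pa_x\vf+\theta^2c.
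\]
When $\theta=0$ we take $c=0$, and $\B$ is the Neumann operator. A \emph{weak solution} in $O$ is a function $h$ with $h,\gr h\in L^2_{loc}(O,\gamma\,dp)$ and $\int\gamma\langle\gr h,\gr\zeta\rangle=0$ for all $\zeta\in C_c^\infty(O)$.

\begin{lemma}\label{weak}
A bounded weak solution $h$ is piecewise smooth and satisfies $\B h=0$. On compact subsets of $O$, each one-sided derivative of $h$ is bounded by $C\sup|h|$, with $C$ independent of $h$.
\end{lemma}

\begin{proof}
For $Z\in\w$ let $\tau_tf(p)=f(\exp(tZ)p)-f(p)$, and let $\|\cdot\|_K$ denote the norm of $L^2(K,\gamma\,dp)$. We claim that for $K\Subset K'\Subset O$ and small $t$,
\begin{equation}\label{diff}
\|\tau_tf\|_K\le C|t|^{1/\sigma}\|\gr f\|_{K'}.
\end{equation}
By \eqref{nsw}, $d_C(p,\exp(tZ)p)\le s:=C|t|^{1/\sigma}$ in $K'$. For $p=(x,y)\in K$ with $x>0$, let $p'=(x+\Lambda s,y)$. Then $B(p',\Lambda s)\subset K'\cap\{x>0\}$. We estimate $\tau_tf(p')$ by \eqref{haj} with $g=|\gr f|\chi_{K'\cap\{x>0\}}$, and $\tau_tf(p)-\tau_tf(p')$ by integrating $\pa_xf$ along two segments of length $\Lambda s$. The maximal theorem gives \eqref{diff} on the side $x>0$. The other side is treated in the same way.

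The operator $\tau_t$ maps weak solutions to weak solutions. Alternating \eqref{diff} with the Caccioppoli inequality, we find $\|\tau_t^jh\|_K\le C_j|t|^{j/\sigma}\sup|h|$ for every $j$. By the Leibniz rule for differences, the same bound holds for $\zeta h$ if $\zeta\in C_c^\infty(O)$. Translation by $\exp(tZ)$ is a unitary group on $L^2(\gamma\,dp)$, generated by the right-invariant field $\tilde Z$. The bound with $t=1/R$ shows that the spectral measure of $\zeta h$ gives mass $O(R^{-2j/\sigma})$ to the frequencies of modulus between $R$ and $2R$. Hence $\tilde Z^i(\zeta h)\in L^2(\gamma\,dp)$ for all $i$.

The powers $\tilde Z^i$, $Z\in\w$, span the right-invariant differential operators of $\W$. Thus all $y$-derivatives of $h$ are locally square integrable up to $\W$. By \eqref{split} and induction, so are all derivatives on each side, and the Sobolev embedding gives the estimates. If $\theta>0$, then $h$ is continuous across $\W$ because $\pa_xh\in L^2_{loc}(O)$. An integration by parts gives $\B h=0$.
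\end{proof}

The next proposition takes the place of a Harnack inequality at the free boundary. It assumes no continuity on $\W$.

\begin{proposition}\label{linear}
Let $-M\le\underline w\le\overline w\le M$ be, respectively, lower and upper semicontinuous in $B_1\cap\G_\theta$, and suppose that off $\W$ they coincide with a harmonic function $w$. Assume that for every $q\in\W\cap B_1$ and every piecewise smooth $\phi$:
\begin{itemize}
\item[(a)] if $\underline w-\phi$ has a local minimum at $q$ and the one-sided limits of $\lap\phi$ at $q$ are positive, then $\B\phi(q)\le0$;
\item[(b)] if $\overline w-\phi$ has a local maximum at $q$ and the one-sided limits of $\lap\phi$ at $q$ are negative, then $\B\phi(q)\ge0$.
\end{itemize}
Then $\underline w=\overline w=:w$ in $B_{r_0}\cap\G_\theta$. In this set $w$ is piecewise smooth, $\B w=0$, and the one-sided derivatives of order $n$ are bounded by $C_nM$. The constants $r_0$ and $C_n$ do not depend on $w$ or $M$.
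\end{proposition}

\begin{proof}
Let $b=s^2-x^2-|y|^2$ and $E=\{b>0\}$. Since $\lap b(e)=-2m$, we can fix $s<1$ so that $\overline E\subset B_1$ and $\lap b\le-1$ in $E$. Choose $r_0$ with $B_{r_0}\Subset E$. Integration in $x$ gives $\int\gamma\zeta^2\le C\int\gamma|\gr\zeta|^2$ for $\zeta\in C_c^\infty(E)$. Hence each Euclidean Lipschitz function $f$ on $\overline E$ determines a unique weak solution $Hf$ in $E$ with the boundary values of $f$ in the variational sense. The map $H$ is linear and obeys the weak maximum principle, and $\|Hf\|_{L^2(E,\gamma dp)}$ is bounded by a constant times the Euclidean Sobolev norm $\|f\|_{H^1(E)}$.

Let $\eta=\eta(x)$ be a smooth cut-off function with $0\le\eta\le1$ and $\eta=1$ near $0$. Set
\[
f_\pm=(1-\eta)w\pm M\eta,\qquad h_\pm=Hf_\pm.
\]
The functions $f_\pm$ are smooth, and $\pa_xf_\pm=\pa_xb=0$ on $\W$. For large $K$, therefore, $f_\pm+Kb$ is a weak supersolution and $f_\pm-Kb$ is a weak subsolution, so that $|h_\pm-f_\pm|\le Kb$. With Lemma \ref{weak}, this shows that $h_\pm$ is piecewise smooth in $E$, continuous up to $\pa E$, and equal to $f_\pm$ there. Also $|h_\pm|\le M$.

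For $\kappa>0$ let $\phi=h_++\kappa(b+1-|x|)$. Then $\overline w\le\phi$ on $\pa E$, $\lap\phi\le-\kappa$ off $\W$, and $\B\phi=-\kappa(1+\theta^2)<0$. By harmonicity and (b), $\overline w-\phi$ has no maximum point in $E$. Letting $\kappa\to0$, and arguing symmetrically with (a), we obtain
\[
h_-\le\underline w\le\overline w\le h_+\quad\text{in }E\cap\G_\theta,\qquad h_+-h_-=2M\,H\eta.
\]
The sphere $\pa E\cap\W$ has codimension two. There are thus Lipschitz functions $\psi\ge0$, equal to $1$ near it, with $\|\psi\|_{H^1(E)}$ arbitrarily small. If the support of $\eta$ is small enough, then $\eta\le\psi$ on $\pa E$, and so $0\le H\eta\le H\psi$. Hence $h_+-h_-\to0$ in $L^2(E,\gamma\,dp)$ along a sequence of cut-offs. By Lemma \ref{weak}, along a subsequence $h_+$ and $h_-$ converge in $B_{r_0}$, with all one-sided derivatives, to a common limit. The conclusion follows.
\end{proof}

\section{Proof of Theorem \ref{flat}}\label{S:flat}

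Fix a two-plane solution and an integer $k\ge1$. Put $\theta=\beta/\alpha\in[0,1)$, so that $(1-\theta^2)\alpha^2=1$. Constants in this section depend on $\G$, $\nu$, $\theta$ and $k$. By a \emph{triple} we mean
\[
T=(d,P,R)\in\Pol_k\times\Pol_{k-1}\times\Pol_{k-2}\qquad\text{with }d(e)=0.
\]
It represents the function $d^+-Pd^-$. The two-plane solution corresponds to the \emph{flat triple} $T_0=(\alpha x,\theta,0)$. The \emph{defect} of $T$ is
\[
\mathcal D(T)=\big(\lap d,\ \lap(dP),\ (1-P^2)|\gr d|^2-1-dR\big).
\]
The term $dR$ is there because the free boundary condition is required only on $\{d=0\}$. Let $\mathcal N(T)$ be obtained by truncating the three components of $\mathcal D(T)$ at the weighted degrees $k-2$, $k-2$ and $k-1$.

\begin{definition}
The triple $T$ is \emph{approximating} if $\mathcal N(T)=0$. A function $u$ is \emph{$\ve$-close to $T$} in a set if, in that set,
\[
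(d-\ve)^+\le u^+\le(d+\ve)^+\qquad\text{and}\qquad|u^--Pd^-|\le\ve.
\]
\end{definition}

The hypothesis of Theorem \ref{flat} implies that $u$ is $(1+\alpha)\ve$-close to $T_0$ in $B_1$. The polynomial maps $\mathcal D$ and $\mathcal N$ vanish at $T_0$ and have the same differential there, namely
\begin{equation}\label{L}
\mathcal L(d',P',R')=\big(\lap d',\ \lap(\theta d'+\alpha xP'),\ 2\alpha[(1-\theta^2)\pa_xd'-\alpha\theta P']-\alpha xR'\big).
\end{equation}

\begin{lemma}\label{correct}
Let $T_j\to T_0$ be approximating triples, let $\ve_j\to0$, and let $T'$ be a triple with $\mathcal LT'=0$. Then there are approximating triples $\tilde T_j=T_j+\ve_jT'+o(\ve_j)$.
\end{lemma}

\begin{proof}
We first show that $\mathcal L$ maps onto $\Pol_{k-2}\times\Pol_{k-2}\times\Pol_{k-1}$. Given $(f_1,f_2,f_3)$, Lemma \ref{alg} provides $d'=xS$ with $\lap d'=f_1$ and $S=\alpha f_3/2$ on $\W$. It also provides $P'$ with $\alpha\lap(xP')=f_2-\theta f_1$ and $P'=0$ on $\W$. The third equation then holds on $\W$, and division by $x$ determines $R'$.

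Thus $\mathcal N$ is a submersion at $T_0$, and every $T$ near $T_0$ lies within $C\|\mathcal N(T)\|$ of an approximating triple. Since $\mathcal N(T_j)=0$ and $\mathcal LT'=0$, we have $\mathcal N(T_j+\ve_jT')=o(\ve_j)$.
\end{proof}

The proof of the theorem has three steps: improvement of the approximation at one scale; expansions of order $k$ at free boundary points; and passage to Euclidean smoothness.

\medskip
\noindent\textbf{Step 1:} Improvement of the approximation.

\begin{lemma}[Compactness Lemma]\label{MCL}
There exist $\rho\in(0,\frac12)$, $C_0$ and $\delta>0$ with the following property. Let $u$ be a viscosity solution in $B_1$ with $e\in\F(u)$. Suppose that $u$ is $\ve$-close in $B_1$ to an approximating triple $T$, where
\[
0<\ve\le\delta,\qquad\|T-T_0\|\le\delta,\qquad\|\mathcal D(T)\|\le\delta\ve.
\]
Then $u$ is $\rho^{k+1/2}\ve$-close in $B_\rho$ to an approximating triple $\tilde T$ with $\|\tilde T-T\|\le C_0\ve$.
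\end{lemma}

\begin{proof}
The constants $\rho$ and $C_0$ are fixed at the end, in terms of the constants in Proposition \ref{linear} and Theorem \ref{KN} alone. If no $\delta$ works, there are counterexamples $u_j$, $\ve_j$, $T_j=(d_j,P_j,R_j)$ with
\begin{equation}\label{seq}
\ve_j\to0,\qquad T_j\to T_0,\qquad\mathcal D(T_j)=o(\ve_j).
\end{equation}
We take $j$ large and pass to subsequences freely. Let $\Om_j=\{u_j>0\}\cup\F(u_j)$. Within $B_1$ we have $\{d_j>\ve_j\}\subset\{u_j>0\}$ and $\Om_j\subset\{d_j\ge-\ve_j\}$.

\smallskip
\emph{Two observations.} Let $O'\Subset O\subset B_1$ be fixed open sets, and let $D_j=d_j+\ve_j\vf_j$ with $\vf_j$ bounded in $C^2(O)$.

(A) If $u_j\le D_j$ in $\Om_j\cap O$, then clearly $u_j^+\le D_j^+$ in $O$. If $u_j\ge D_j$ in $\Om_j\cap O$, then $u_j^+\ge D_j^+$ in $O'$. Indeed, suppose that $p\in O'\setminus\Om_j$ and $D_j(p)>0$. Increasing $x$ by $C\ve_j$, we move from $p$ into $\{d_j>\ve_j\}$. On the way $D_j$ increases and we meet a point of $\F(u_j)$. There $u_j=0<D_j$, a contradiction.

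(B) There is $C$, independent of $j$, such that
\begin{align*}
u_j^+\ge D_j^+\text{ in }O\quad&\Longrightarrow\quad u_j^-\le(P_j+C\ve_j)D_j^-\text{ in }O',\\
u_j^+\le D_j^+\text{ in }O\quad&\Longrightarrow\quad u_j^-\ge(P_j-C\ve_j)D_j^-\text{ in }O'.
\end{align*}
To see this, note that $u_j^--P_jD_j^-=O(\ve_j)$ and $\lap(P_jD_j)=O(\ve_j)$. In the first case $u_j^-$ is subharmonic and vanishes in $\{D_j\ge0\}$. In the second case $u_j\le0$ in the open set $\{D_j<0\}$, so $u_j^-$ is harmonic there, and it is nonnegative everywhere. Now apply Lemma \ref{barrier} to $\pm(u_j^--P_jD_j^-)/(C\ve_j)$.

\smallskip
\emph{The limit function.} If $\theta>0$, let $G_j=B_1$ and $v_j=u_j^+-u_j^-/P_j$. If $\theta=0$, let $G_j=\Om_j$ and $v_j=u_j$. In both cases set
\[
w_j=\frac{v_j-d_j}{\ve_j}\quad\text{on }G_j.
\]
Then $|w_j|\le M=M(\theta)$ and $w_j(e)=0$. On compact subsets of $B_1\cap\{x>0\}$, $w_j$ is harmonic. If $\theta>0$, then on compact subsets of $B_1\cap\{x<0\}$ we have $\lap(P_jw_j)=-\lap(d_jP_j)/\ve_j$, a polynomial which tends to $0$. We may thus assume that $w_j$ converges locally uniformly in $(B_1\cap\G_\theta)\setminus\W$ to a harmonic function. For $p\in B_1\cap\G_\theta$, let $\overline w(p)$ and $\underline w(p)$ be the largest and the smallest subsequential limit of $w_j(p_j)$, over all $p_j\in G_j$ with $p_j\to p$. These functions are upper and lower semicontinuous, respectively.

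\smallskip
\emph{The condition on $\W$.} We verify (a) and (b) of Proposition \ref{linear} for $\phi=\vf+cx^-$. Modifying $\vf$ by $\mp|p-q|_e^4$, we may assume that the extremum at $q$ is strict on the closure of a small neighborhood $O$.

\emph{Case $\theta>0$.} We have $v_j^-/\alpha\to x^-$ uniformly. In case (a), therefore, the function $w_j-\vf-cv_j^-/\alpha$ attains its minimum $t_j$ over $\overline O$ at points $q_j\to q$, and $t_j$ is bounded. Put
\[
D_j=d_j+\ve_j(\vf+t_j),\qquad\Theta_j=\frac{P_j}{1+\ve_jc/\alpha}.
\]
The minimum property reads $u_j^+-u_j^-/\Theta_j\ge D_j$. Equivalently, $u_j\ge D_j^+-\Theta_jD_j^-$ in $O$, with equality at $q_j$. By \eqref{seq},
\[
\lap D_j=\ve_j\lap\vf,\qquad\lap(\Theta_jD_j)=\ve_j\theta\lap(\vf-cx)+o(\ve_j),
\]
and both are positive at $q_j$. Since $u_j$ is harmonic where it does not vanish, we must have $u_j(q_j)=D_j(q_j)=0$. As $u_j>0$ where $D_j>0$, it follows that $q_j\in\F(u_j)$.

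In case (b) the inequalities are reversed, and again $u_j(q_j)=D_j(q_j)=0$. If $q_j$ were not in $\F(u_j)$, the strong maximum principle would give $u_j\equiv0$ near $q_j$. This is impossible, because $u_j<0$ where $D_j<0$.

We apply Definition \ref{D:visc} with constants tending to $\theta_j=\Theta_j(q_j)$, from above in case (a) and from below in case (b). We obtain
\begin{equation}\label{fbj}
(1-\theta_j^2)|\gr D_j(q_j)|^2\le1\ \text{ in case (a)},\qquad(1-\theta_j^2)|\gr D_j(q_j)|^2\ge1\ \text{ in case (b)},
\end{equation}
where
\begin{equation}\label{thj}
\theta_j^2=P_j(q_j)^2-2\ve_j\theta^2c(q)/\alpha+o(\ve_j).
\end{equation}

\emph{Case $\theta=0$.} Let $t_j$ be the extremum of $w_j-\vf$ over $\Om_j\cap\overline O$, attained at $q_j\to q$, and define $D_j$ as before. The sign of $\lap D_j$ excludes $u_j(q_j)>0$. Hence $q_j\in\F(u_j)$ and $D_j(q_j)=0$. By (A) and (B), $D_j^+-\theta_jD_j^-$ touches $u_j$ at $q_j$, from below in case (a) and from above in case (b), if we set, respectively,
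\[
\theta_j=|P_j(q_j)|+2C\ve_j,\qquad\theta_j=\big(P_j(q_j)-2C\ve_j\big)^+.
\]
This gives \eqref{fbj}. Since $P_j\to0$, \eqref{thj} also holds, provided that $P_j(q_j)^-=o(\sqrt{\ve_j})$. Suppose instead that $P_j(q_j)\le-a\sqrt{\ve_j}$ for some $a>0$. Let $p_j$ be obtained from $q_j$ by decreasing $x$ by $2\sqrt{\ve_j}/a$. Since $d_j(q_j)=O(\ve_j)$, $\pa_xd_j\to1$ and $\pa_xP_j\to0$, we find $(P_jd_j^-)(p_j)\le-(2+o(1))\ve_j$. This contradicts $P_jd_j^-\ge u_j^--\ve_j\ge-\ve_j$.

In both cases $d_j(q_j)=O(\ve_j)$ and $R_j\to0$, so \eqref{seq} gives $(1-P_j^2)|\gr d_j|^2=1+o(\ve_j)$ at $q_j$. Moreover $|\gr D_j|^2=|\gr d_j|^2+2\alpha\ve_j\pa_x\vf+o(\ve_j)$. With \eqref{thj} this yields
\[
(1-\theta_j^2)|\gr D_j(q_j)|^2=1+2\alpha\ve_j\,\B\phi(q)+o(\ve_j),
\]
and (a), (b) follow from \eqref{fbj}.

Proposition \ref{linear} now provides a piecewise smooth $w$ with $\B w=0$, such that $w_j(p_j)\to w(p)$ whenever $p_j\in G_j$ and $p_j\to p\in B_{r_0}$. In particular $w(e)=0$.

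\smallskip
\emph{The negative phase.} If $\theta>0$, set $z=\theta w$ in $\{x\le0\}$. If $\theta=0$, consider $z_j=(P_jd_j^--u_j^-)/\ve_j$, which is bounded by $1$. On compact subsets of $B_1\cap\{x<0\}$ it equals $(u_j-d_jP_j)/\ve_j$, so it converges there to a harmonic function $z$. Observation (B) with $D_j=d_j\mp\ve_j$ gives $|z_j|\le Cx^-+o(1)$ in $B_{1/2}$. Hence $z$, extended by zero to $\{x\ge0\}$, is continuous in $B_{1/2}$, and $z_j\to z$ uniformly there. By Theorem \ref{KN}, $z$ is smooth up to $\W$ from the side $x<0$, with uniform bounds. In both cases
\begin{equation}\label{trans}
z=\theta w,\qquad\pa_xw|_{x=0^+}=\theta\,\pa_xz|_{x=0^-}\qquad\text{on $\W$, near }e.
\end{equation}

\smallskip
\emph{The new triple.} Let $d'$ and $Y$ be the $k$-th Taylor polynomials at $e$ of $w|_{\{x\ge0\}}$ and $z|_{\{x\le0\}}$. They are harmonic, and $d'(e)=0$. By \eqref{trans}, $Y=\theta d'+\alpha xP'$ for some $P'\in\Pol_{k-1}$, and $(1-\theta^2)\pa_xd'-\alpha\theta P'$ vanishes on $\W$. In view of \eqref{L}, there is $R'$ such that $T'=(d',P',R')$ satisfies $\mathcal LT'=0$. Moreover $\|T'\|\le C_1$, with $C_1$ independent of the sequence. Let $\tilde T_j=(\tilde d_j,\tilde P_j,\tilde R_j)$ be given by Lemma \ref{correct}. For $\rho<\min(r_0,\frac12)/4$ we claim that
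\begin{equation}\label{impr}
\sup_{\Om_j\cap B_{2\rho}}|u_j-\tilde d_j|+\sup_{B_{2\rho}}|u_j^--\tilde P_j\tilde d_j^-|\le\big(C_2\rho^{k+1}+o(1)\big)\ve_j,
\end{equation}
with $C_2$ independent of the sequence and of $\rho$.

On $\Om_j$ we have $x\ge-o(1)$ and $u_j-\tilde d_j=\ve_j(w_j-d'+o(1))$, which bounds the first term. If $\theta=0$, then
\[
u_j^--\tilde P_j\tilde d_j^-=\ve_j\big(Y\chi_{\{x<0\}}-z+o(1)\big),
\]
which bounds the second. If $\theta>0$, then $w=d'-\frac\alpha\theta P'x^-+O(\rho^{k+1})$ in $B_{2\rho}$, and therefore
\[
v_j=\tilde d_j^+-\frac{\tilde P_j}{P_j}\,\tilde d_j^-+\big(O(\rho^{k+1})+o(1)\big)\ve_j.
\]
Taking negative parts and multiplying by $P_j$ completes the proof of \eqref{impr}.

We finally fix $C_0=C_1+1$, and $\rho$ such that $C_2\rho^{1/2}\le\frac12$. By \eqref{impr} and (A), applied with $D_j=\tilde d_j\pm\rho^{k+1/2}\ve_j$, the triple $\tilde T_j$ satisfies the conclusion of the lemma for large $j$. This is a contradiction.
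\end{proof}

\noindent\textbf{Step 2:} Expansions of order $k$.

\begin{lemma}\label{expand}
Let $u$ be a viscosity solution which is $\ve$-close to $T_0$ in $B_1$, with $\ve$ small enough. For each $q\in\F(u)\cap B_{1/2}$ there is an approximating triple $T^q$, with $\|T^q-T_0\|\le C\ve$, such that $u(q\,\cdot)$ is $C\ve r^{k+1/2}$-close to $T^q$ in $B_r$ for all $r\le\frac12$.
\end{lemma}

\begin{proof}
Since $|\alpha x(q)|\le\ve$ and $x$ is a homomorphism, $u_{q,1/2}$ is $4\ve$-close to $T_0$ in $B_1$. It thus suffices to treat $q=e$ and all $r\le1$. For a triple $T$ set
\[
T_{(r)}=(r^{-1}d\circ\delta_r,\ P\circ\delta_r,\ rR\circ\delta_r).
\]
This operation fixes $T_0$ and preserves approximating triples, and for $r\le1$
\begin{equation}\label{scale}
r^{k-1}\|T\|\le\|T_{(r)}\|\le\|T\|.
\end{equation}
The map $\mathcal D-\mathcal N$ vanishes to second order at $T_0$. Hence, for approximating $T$ with $\|T-T_0\|\le1$,
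\begin{equation}\label{defect}
\|\mathcal D(T_{(r)})\|\le r^k\|\mathcal D(T)\|\le Cr^k\|T-T_0\|^2.
\end{equation}

We construct approximating triples $T^0=T_0,T^1,\dots$ such that $u$ is $\ve\rho^{i(k+1/2)}$-close to $T^i$ in $B_{\rho^i}$, and
\begin{equation}\label{incr}
\|(T^{i+1}-T^i)_{(\rho^i)}\|\le C_0\ve\rho^{i(k-1/2)}.
\end{equation}
Suppose that $T^0,\dots,T^i$ have been found, and let $r=\rho^i$. By \eqref{scale} and \eqref{incr}, $\|T^{l+1}-T^l\|\le C_0\ve\rho^{l/2}$ for $l<i$, so $\|T^i-T_0\|\le C\ve$. By \eqref{defect}, $\|\mathcal D(T^i_{(r)})\|\le C\ve^2r^k\le\delta\ve r^{k-1/2}$ if $\ve$ is small. Lemma \ref{MCL} then applies to $u_{e,r}$ and $T^i_{(r)}$, with $\ve r^{k-1/2}$ in place of $\ve$. Scaling back, we obtain $T^{i+1}$.

The triples $T^i$ converge to an approximating triple $T^e$. By \eqref{scale} and \eqref{incr},
\[
\|(T^e-T^i)_{(\rho^i)}\|\le C_0\ve\sum_{l\ge i}\rho^{(l-i)(1-k)}\rho^{l(k-1/2)}\le C\ve\rho^{i(k-1/2)}.
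\]
This proves the assertion for $r=\rho^i$, and hence for all $r\le1$.
\end{proof}

\noindent\textbf{Step 3:} Euclidean smoothness. Let $u$ be as in Theorem \ref{flat}, with $\ve$ so small that Lemma \ref{expand} applies with $k=1$. Fix $q_0\in\F(u)\cap B_{1/2}$. Then $T^{q_0}=(\alpha'x_{\nu'},\theta',0)$, with $\alpha'>0$ and $(1-\theta'^2)\alpha'^2=1$. Moreover $\theta'\ge0$, because $u^-\ge0$. Thus $T^{q_0}$ is a flat triple, and $u_{q_0,r}$ is $Cr^{1/2}$-close to it in $B_1$.

Let $n\ge1$ and $k=\sigma(n+1)$. For small $r$, Lemma \ref{expand} applies with this $k$ to $u_{q_0,r}$ and the flat triple $T^{q_0}$. We rename this function $u$ and use the coordinates associated with $\nu'$. For $q=(x_q,y_q)\in\F(u)\cap B_{1/2}$ let $D_q(p)=d^q(q^{-1}p)$, where $d^q$ is the first component of $T^q$. These polynomials are uniformly bounded, $D_q(q)=0$, and $\pa_xD_q\ge\frac12$ in $B_1$ if $r$ is small. By \eqref{nsw},
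\begin{equation}\label{trap}
\big(D_q(p)-C|p-q|_e^{n+1}\big)^+\le u^+(p)\le\big(D_q(p)+C|p-q|_e^{n+1}\big)^+\qquad\text{in }B(q,\tfrac12).
\end{equation}
Consequently there is $L$ such that, within a fixed Euclidean distance from any such $q$, we have $u>0$ where $x-x_q>L|y-y_q|$, and $u\le0$ where $x-x_q<-L|y-y_q|$. It follows that $\{u>0\}=\{x>g(y)\}$ near $e$, with $g$ Lipschitz in the Euclidean sense.

By the implicit function theorem, $\{D_q=0\}$ is near $q$ the graph of a function $g_q$ with uniformly bounded derivatives. By \eqref{trap}, $|g(y)-g_q(y)|\le C|y-y_q|^{n+1}$. Thus at every point $g$ agrees with a polynomial of degree $n$ up to a uniform error of order $n+1$. By Campanato's characterization of H\"older spaces, $g\in C^{n,1}$.

Since $q_0$ and $n$ are arbitrary, the free boundary of the original solution is $C^\infty$ in $B_{1/2}$. It is non-characteristic, being transversal to $X_{\nu'}=\pa_x$. By Theorem \ref{KN}, the solution is smooth up to it from each side. The expansion of order one gives $|\gr u^+|^2-|\gr u^-|^2=(1-\theta'^2)\alpha'^2=1$ at $q_0$. This proves Theorem \ref{flat}.\qed

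\section{Proof of Theorem \ref{main}}\label{S:main}

\subsection{Lipschitz continuity}

\begin{proposition}\label{Lip}
Let $F:\R\to[0,1]$ be a Borel function. Every local minimizer of $\int(|\gr u|^2+F(u))\,dp$ satisfies \eqref{lip}, with $C=C(\G)$.
\end{proposition}

\begin{proof}
Let $\|f\|_r$ denote the root mean square of $|f|$ over $B_r$. The class of functionals is invariant under the rescalings $u_{q,r}$. It therefore suffices to show that $|\gr u(e)|\le CK$, where $K=1+\|\gr u\|_1$, when $B_1\Subset\Om$ and $e$ is a Lebesgue point of $\gr u$.

Every $\xi\in\R^m$ is the horizontal gradient of a linear function, which is harmonic. By the Poincar\'e inequality and the interior estimates, there is thus $C_1\ge1$ such that, for $h$ harmonic in $B_r$ and $\rho\le\frac12$,
\begin{equation}\label{harm}
|\gr h(e)-\xi|+\rho^{-1}\sup_{B_{\rho r}}|\gr h-\gr h(e)|\le C_1\|\gr h-\xi\|_r.
\end{equation}
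We fix $\rho=1/(8C_1)$. If $h$ is the harmonic replacement of $v$ in $B_r$, then
\begin{equation}\label{orth}
\|\gr v-\xi\|_r^2=\|\gr h-\xi\|_r^2+\|\gr(v-h)\|_r^2.
\end{equation}

For $|\xi|\ge1$ put
\[
s_\xi(t)=\sqrt{1+F(t)/|\xi|^2},\qquad\mathcal E(\xi,r)=\|\gr u-s_\xi(u)\xi\|_r,
\]
and note that $|s_\xi\xi-\xi|\le1$. We claim that there is $M=M(\G)\ge2$ with the following property: if $|\xi|\ge M$ and $\mathcal E:=\mathcal E(\xi,r)\le|\xi|/(2C_1)$, then for some $\xi'$
\begin{equation}\label{decay}
|\xi'-\xi|\le C_1\mathcal E,\qquad\mathcal E(\xi',\rho r)\le\mathcal E/2.
\end{equation}

Let $S$ and $\Psi$ be primitives of $s_\xi$ and $1/s_\xi$. They are bi-Lipschitz, and the chain rule applies to them, since Sobolev functions are absolutely continuous on almost every integral curve of each $X_i$. For $f\in W^{1,2}(B_r)$ we have
\[
|\gr f|^2+F(f)=s_\xi(f)^2\,|\gr\Psi(f)-\xi|^2+2\langle\xi,\gr S(f)\rangle-|\xi|^2.
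\]
The integral of the last two terms depends only on the boundary values of $f$. Let $v=\Psi(u)$, so that $\gr u-s_\xi(u)\xi=s_\xi(u)(\gr v-\xi)$, and let $h$ be the harmonic replacement of $v$ in $B_r$. Comparing $u$ with $\Psi^{-1}(h)$, we find
\[
\|\gr v-\xi\|_r^2\le\mathcal E^2\le(1+|\xi|^{-2})\|\gr h-\xi\|_r^2.
\]
By \eqref{orth}, $\|\gr h-\xi\|_r\le\mathcal E$ and $\|\gr(v-h)\|_r\le\mathcal E/|\xi|$. Take $\xi'=\gr h(e)$. Then \eqref{harm} gives $|\xi'-\xi|\le C_1\mathcal E\le|\xi|/2$, whence $|s_\xi-s_{\xi'}|\le C\mathcal E|\xi|^{-3}$. Therefore
\[
\mathcal E(\xi',\rho r)\le2\|\gr v-\xi'\|_{\rho r}+|\xi'|\sup|s_\xi-s_{\xi'}|\le\Big(2C_1\rho+\frac{2\rho^{-Q/2}}{|\xi|}+\frac C{|\xi|^2}\Big)\mathcal E.
\]
Since $2C_1\rho=\frac14$, \eqref{decay} holds if $M$ is large.

Now let $a_i$ be the mean of $\gr u$ over $B_{\rho^i}$, and let $\omega_i=\|\gr u-a_i\|_{\rho^i}$. The harmonic replacement $h$ of $u$ itself in $B_{\rho^i}$ satisfies $\|\gr(u-h)\|_{\rho^i}\le1$, because $0\le F\le1$. By \eqref{harm} and \eqref{orth}, $\omega_{i+1}\le\omega_i/8+\rho^{-Q/2}$. Also $|a_{i+1}-a_i|\le\rho^{-Q/2}\omega_i$. Hence, with $A=CK$,
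\[
|a_0|\le A,\qquad\omega_i+1\le A,\qquad|a_{i+1}-a_i|\le A\qquad\text{for all }i.
\]
Let $L=M+4C_1A$. If $|a_i|\le L$ for all $i$, we are done. Otherwise let $i$ be the first index with $|a_i|>L$, and put $\xi_0=a_i$. Then $|\xi_0|\le L+A$ and $\mathcal E(\xi_0,\rho^i)\le A$. By induction, \eqref{decay} yields vectors $\xi_l$ with
\[
\mathcal E(\xi_l,\rho^{i+l})\le2^{-l}A,\qquad|\xi_l-\xi_0|\le2C_1A(1-2^{-l}).
\]
The induction continues because these bounds imply $|\xi_l|\ge M+2C_1A$. We conclude that $\|\gr u\|_{\rho^{i+l}}\le A+|\xi_l|+1\le CK$ for all $l$.
\end{proof}

By \eqref{haj}, minimizers are thus locally Lipschitz continuous.

\subsection{The free boundary}
We follow the scheme of \cite{AC,ACF}, with a comparison inequality in place of domain variations.

\begin{lemma}\label{props}
Let $u$ be a local minimizer of \eqref{J}.
\begin{itemize}
\item[(i)] There is $c=c(\G)>0$ such that $\sup_{B(q,r)}u\ge cr$ whenever $q\in\F(u)$ and $B(q,r)\Subset\Om$.
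\item[(ii)] The function $u$ is a viscosity solution of \eqref{fbp}.
\item[(iii)] A locally uniform limit of local minimizers with locally uniformly bounded horizontal gradients is a local minimizer.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D$ be smooth, $\theta\ge0$, $U=D^+-\theta D^-$ and $g=1-(1-\theta^2)|\gr D|^2$. For $v\in W^{1,2}$ let $\theta_v=1$ where $v>0$, and $\theta_v=\theta$ elsewhere. Then, almost everywhere,
\[
|\gr v|^2+\chi_{\{v>0\}}=|\gr v-\theta_v\gr D|^2+2\langle\gr(v^+-\theta v^-),\gr D\rangle+g\chi_{\{v>0\}}-\theta^2|\gr D|^2.
\]
The first term on the right vanishes for $v=U$. If $O\Subset\Om$ is open and $u=U$ on $\pa O$, minimality and an integration by parts give
\begin{equation}\label{comp}
0\le-2\int_O\big[(U^+-u^+)-\theta(U^--u^-)\big]\lap D+\int_Og\big(\chi_{\{U>0\}}-\chi_{\{u>0\}}\big).
\end{equation}

(i) We may assume that $q=e$ and $r=1$. Let $D_0=2-\psi(a\Gamma)$, where $\psi$ is smooth and nondecreasing, $\psi(t)=t$ for $t\le2$, and $\psi=3$ for large $t$. Then $D_0$ is smooth, negative near $e$, and harmonic where it is positive. For small $a>0$ it exceeds $1$ outside $B_{1/2}$. Suppose that $u\le\ve$ in $B_1$. We use \eqref{comp} with $D=\ve D_0$, $\theta=0$ and $O=B_1\cap\{u>D^+\}$. Both integrands vanish where $D>0$, so
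\[
0\le\int_{\{u>0\ge D\}}(2u\lap D-g)\le(C\ve^2-1)\,|\{u>0\ge D\}|.
\]
For small $\ve$ this forces $u\le0$ near $e$, contrary to $e\in\F(u)$.

(ii) In a ball where $u>0$, or where $u\le0$, harmonic replacement does not increase the second term of $J$. Hence $u$ is harmonic off $\F(u)$. Suppose that one of the conditions in Definition \ref{D:visc} fails for some $q$, $\theta_0$, $D_0$. We use upper signs if the test function lies below $u$, and lower signs otherwise. Set
\[
\theta=\frac{\theta_0}{1\mp2\eta},\qquad D_1=(1\mp\eta)D_0\pm KD_0^2,\qquad D=D_1\pm\Big(\frac{s^2}4-|p-q|_e^2\Big).
\]
Choose $\eta>0$ small, then $K$ large, then $s$ small, so that $\pm g<0$, $\pm\lap D>0$ and $K|D_0|\le\eta$ in $E=\{|p-q|_e<s\}$. By the last inequality, $D_1^+-\theta D_1^-$ lies on the same side of $u$ as the original test function. Hence $O=E\cap\{\pm(U-u)>0\}$ is compactly contained in $E$. Both terms in \eqref{comp} are nonpositive. The first is strictly negative: with upper signs $U(q)>0=u(q)$, and with lower signs there are points near $q$ at which $u>0\ge U$. This is a contradiction.

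(iii) Let $u_j\to u$, and let $v-u\in W^{1,2}$ have compact support in an open set $O\Subset\Om$ with $|\pa O|=0$. Let $\zeta$ be a cut-off function equal to $1$ on $O$ and supported in $O'\Supset O$. Comparison of $u_j$ with $v+(1-\zeta)(u_j-u)$ gives
\[
J(u_j,O)\le J(v,O)+C|O'\setminus O|+o(1),
\]
with $C$ independent of $\zeta$. We conclude by lower semicontinuity, letting $j\to\infty$ and then shrinking $O'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The measure $\mu=\lap u^+$ is nonnegative and supported on $\F(u)$. We claim that, for $q$ in a compact subset of $\F(u)$ and small $r$, the ball $B=B(q,r)$ satisfies
\begin{equation}\label{dens}
|B\cap\{u>0\}|\ge cr^Q,\qquad|B\cap\{u\le0\}|\ge cr^Q,\qquad\mu(B)\ge cr^{Q-1}.
\end{equation}
The first bound follows from Lemma \ref{props}(i) and Lipschitz continuity. If one of the others fails, there are rescalings $u_j=u_{q_j,r_j}$, converging uniformly in $B_1$ to some $u_0$, such that $|B_1\cap\{u_j\le0\}|\to0$ or $\lap u_j^+(B_1)\to0$. In the second case $u_0^+$ is harmonic. In the first case $u_0\ge0$, and the harmonic replacements $h_j$ satisfy $\int_{B_1}|\gr(u_j-h_j)|^2\le|B_1\cap\{u_j\le0\}|$, so again $u_0^+$ is harmonic. As $u_0(e)=0$, the strong maximum principle gives $u_0^+\equiv0$. This contradicts Lemma \ref{props}(i).

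By the last bound in \eqref{dens}, a compact part of $\F(u)$ can be covered by $Cr^{1-Q}$ balls of radius $r$. It therefore has finite $\mathcal H^{Q-1}$ measure. For the same reason, the horizontal gradients of $\min(1,r^{-1}d_C(\cdot,\{u\le0\}))$ are bounded in $L^1_{loc}$ as $r\to0$, so $\{u>0\}$ has locally finite perimeter in $\Om$. By \eqref{dens} and the relative isoperimetric inequality, its perimeter in $B$ is at least $cr^{Q-1}$. Hence a subset of $\F(u)$ of zero perimeter measure is $\mathcal H^{Q-1}$-null.

The regular points form a relatively open set. It thus remains to prove that $q\in\F(u)$ is regular whenever the conclusion of Theorem \ref{AKL}, which is a local statement, holds at $q$ for $\{u>0\}$. Along a subsequence, $u_j=u_{q,r_j}$ converges locally uniformly to a Lipschitz local minimizer $u_0$ in $\G$, and $\{u_j>0\}\to\{x>0\}$ in $L^1_{loc}$. By \eqref{dens}, each compact subset of $\G\setminus\W$ is eventually disjoint from $\F(u_j)$. Hence, for large $j$, $u_j>0$ on any given compact subset of $\{x>0\}$, and $u_j\le0$ on any given compact subset of $\{x<0\}$. In particular $u_0$ is harmonic off $\W$ and vanishes on $\W$.

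We apply Theorem \ref{KN} to $t^{-1}u_0\circ\delta_t$ on either side of $\W$. This gives bounded numbers $a_t$ such that $|u_0-a_tx|\le C|p|^2/t$ on that side, for $|p|\le ct$. Letting $t\to\infty$, we find $u_0=\alpha x^+-\beta x^-$ with $\beta\ge0$. By Lemma \ref{props}, $\alpha>0$ and $\alpha^2-\beta^2=1$. Theorem \ref{flat} with $U=u_0$ now applies to $u_j$ for large $j$, and so $q$ is regular.
\end{proof}

\section{Proof of Theorem \ref{noacf}}\label{S:acf}

Let $\mathfrak z=\{\eta\in\g_1\mid[\eta,\g]=0\}$. Since $\G$ is not Abelian, we can choose a unit vector $\nu\in\g_1$ orthogonal to $\mathfrak z$. In the notation of Section \ref{S:prel}, $\mathfrak z\subset\w$. In $\R^n$ the normal derivative of $\Gamma$ vanishes on each hyperplane through the origin. The construction rests on the failure of this property.

\begin{lemma}\label{noref}
If $\eta\in\g_1$ and $X_\eta\Gamma=0$ on $\W\setminus\{e\}$, then $\eta=0$.
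\end{lemma}

\begin{proof}
If $0\ne\eta\in\w$, then $\Gamma$ is constant on $\{\exp t\eta\mid t>0\}$, contrary to its homogeneity. Suppose that $\eta\notin\w$. Since $\Gamma(\exp(-t\eta)q)=\Gamma(q^{-1}\exp t\eta)$, the right-invariant derivative of $\Gamma$ along $\eta$ also vanishes on $\W\setminus\{e\}$. For $q$ in this set, the curve $t\mapsto\exp(-t\eta)\,q\exp(t\eta)$ stays in it, and so $\Gamma$ is constant along the curve. The level sets of $\Gamma$ are bounded and the curve is polynomial, hence it is constant. Thus $[\eta,\w]=0$. As $\g=\w\oplus\R\eta$, we obtain $\eta\in\mathfrak z\subset\w$, a contradiction.
\end{proof}

Let $\varrho=\Gamma^{1/(2-Q)}$ and $\Sigma=\{\varrho=1\}$. For $0\le\psi\in C_c^\infty(\G\setminus\{e\})$ put
\[
w_\psi(p)=-\int\Gamma(q^{-1}p)\,x(q)\psi(q)\,dq,\qquad\text{so that }\lap w_\psi=x\psi.
\]
The vectors $\gr w_\psi(e)$ form a convex cone, and we claim that it is all of $\R^m$. Otherwise there is $\eta\ne0$ with $X_\eta w_\psi(e)\le0$ for all such $\psi$. This means that $x(q)(X_\eta\Gamma)(q^{-1})\ge0$ for all $q\ne e$. By continuity $X_\eta\Gamma=0$ on $\W\setminus\{e\}$, contrary to Lemma \ref{noref}.

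Starting from any $\psi$ which is positive on $\Sigma$, and adding a second one, we can therefore arrange that $\psi>0$ on $\Sigma$ and that $w=w_\psi$ satisfies $\gr w(e)=\nu$. Define
\[
V(p)=\int_0^\infty\big[w(\delta_tp)-w(e)-t\,x(p)\chi_{\{t<1\}}\big]\frac{dt}{t^2},\qquad p\ne e.
\]
Locally uniformly in $p\ne e$, the bracket and all its derivatives in $p$ are $O(t^2)$ as $t\to0$. They are bounded as $t\to\infty$, because the horizontal derivatives of $w$ of order $j$ are $O(|p|^{2-Q-j})$ at infinity. Hence $V$ is smooth in $\G\setminus\{e\}$, and
\[
\lap V=x\,\Psi,\qquad\Psi(p)=\int_0^\infty t\,\psi(\delta_tp)\,dt>0.
\]
A change of variable gives $V(\delta_sp)=s(V(p)-x(p)\log s)$. Thus $\phi=V+x\log\varrho$ is homogeneous of degree one.

On $\Sigma$ we have $\lap(x^2/\varrho)\ge2-C|x|$. We can therefore fix $\kappa>0$ such that
\begin{equation}\label{pos}
|x|\Psi+\kappa\lap(x^2/\varrho)\ge2\kappa\qquad\text{on }\Sigma.
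\end{equation}
For small $\ve>0$ let
\[
D=x+\ve\phi,\qquad f_\pm=\varrho^{-\ve}\big(\pm D+\ve\kappa D^2/\varrho\big).
\]
The functions $f_\pm$ are homogeneous of degree $\lambda=1-\ve$ and have the sign of $\pm D$. In $C^2$ of a neighborhood of $\Sigma$ we have $f_\pm=\pm x+\ve(\pm V+\kappa x^2/\varrho)+O(\ve^2)$. On $\Sigma\cap\{\pm D>0\}$ we have $\pm x\ge|x|-C\ve$, so \eqref{pos} gives
\[
\lap f_\pm=\ve\big(\pm x\Psi+\kappa\lap(x^2/\varrho)\big)+O(\ve^2)\ge2\kappa\ve-C\ve^2>0
\]
there. By homogeneity, $\lap f_\pm>0$ in all of $\{f_\pm>0\}$.

Let $u_1=\max(f_+,0)$ and $u_2=\max(f_-,0)$, with the value $0$ at $e$. These functions are continuous, nonnegative, and subharmonic where positive, hence subharmonic in $\G$. They are nonzero and homogeneous of degree $\lambda$, and $u_1u_2=0$. Each integral in \eqref{acf} is then a finite positive multiple of $r^{2\lambda}$. This completes the proof.\qed

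\end{document}
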